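\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}

\title{Accelerating Trust-Region Methods with Random Hessians:\\ Global Linear and Local Quadratic Convergence on Convex Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Accelerated second-order methods are only guaranteed to converge sublinearly until Newton's method takes over. We replace this slow phase by a linear one, free of condition numbers, for every convex polynomial of bounded degree. The same holds for every function whose Hessian is within a constant factor of the Hessian of such a polynomial, which need not be known. Our randomized \emph{Accelerated Trust-Region Method with Random Hessians} reaches relative accuracy $\epsilon\ge2^{-n}$ in dimension $n$ with $O(n^{1/3}\log(1/\epsilon))$ second-order oracle calls, and it retains local quadratic convergence. For degree four the exponent drops to $1/5+o(1)$. Deterministic methods need $\Omega(n)$ calls already on quartics. For randomized methods we prove that $1/3$ is the best exponent valid for all degrees, and that $1/5$ is optimal for the class generated by quartics. The main tool is a new concentration theorem: the Hessian of a convex polynomial at a Gaussian point exceeds its mean in norm by at most a factor $n^{o(1)}$.
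\end{abstract}

\section{Introduction}
We study the problem
\begin{equation}\label{eq.main}
f^*=\min_{x\in\R^n}f(x)
\end{equation}
for a convex function $f$, accessed through its value, gradient and Hessian. Near a nondegenerate minimizer, Newton's method doubles the number of correct digits at every step. Far from it, the guarantees are much weaker. For a Lipschitz Hessian they are $O(\epsilon^{-1/3})$ \cite{N08} and the optimal $O(\epsilon^{-2/7})$ \cite{MS,CHJJS,KG,ASS}. Jiang, Zhang, Jiang and Ye \cite{JZJY} asked how much global acceleration is compatible with the local rate. They built two accelerated trust-region methods. One has complexity $\tilde O(\epsilon^{-1/3})$ and finishes quadratically. The other has complexity $\tilde O(\epsilon^{-2/7})$ and no such local guarantee.

More smoothness does not remove the slow phase. With a Lipschitz third derivative, second-order methods attain $\tilde O(\epsilon^{-1/5})$ \cite{KaG}, and the standard hard instance for this rate is already a convex quartic polynomial \cite{N21}. Cutting-plane methods do converge linearly, but they use order $n$ oracle calls per digit \cite{NY}. On that quartic, no deterministic second-order method avoids $\Omega(n)$ calls. So even for the simplest objectives beyond quadratics one may ask:
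\begin{center}\emph{Can a second-order method converge linearly from the start, with far fewer than $n$ calls per digit\\ and no condition number, and still finish quadratically?}\end{center}

\subsection{Motivation and our approach}
The Hessian at the current iterate can miss curvature that appears a short distance away. It does not see a term $\langle a,x\rangle^4$ when $\langle a,x\rangle=0$. The Hessian at a random nearby point does see it. We therefore shape the trust region with random Hessians. Three difficulties arise.

First, a few samples may not represent the mean. The positive semidefinite matrix $\xi\xi^T$, with $\xi$ standard Gaussian, has mean $I$ and rank one. We prove that this cannot happen for the Hessian of a convex polynomial.

Second, shrinking the sampling distribution in some directions can increase the mean Hessian in others. We control this through the mean Taylor remainder, which is monotone and convex.

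Third, the norm changes while momentum accumulates. We only let it grow, and we show that it grows slowly on differences of near-optimal points.

\subsection{Contribution}
Let $\mathcal F_p$ be the class of functions whose Hessian is within a constant factor of that of a convex polynomial of even degree at most $p$ (Assumption~\ref{as.poly}). Put
\[
\alpha_4=\frac15,\qquad \alpha_p=\frac{p-2}{3p-4}<\frac13\quad(p\ge6).
\]
Our method needs $n^{\alpha_p+o(1)}\log(1/\epsilon)$ oracle calls on $\mathcal F_p$, even when the minimizer is degenerate (Theorem~\ref{thm.global}). At a nondegenerate minimizer it converges quadratically (Theorem~\ref{thm.local}). With the lower bounds of Theorem~\ref{thm.lower}, the exponents of $n$ are as follows.
\begin{center}
\begin{tabular}{lccc}\toprule
 & deterministic, lower & randomized, lower & randomized, upper\\\midrule
$\mathcal F_4$ & $1$ & $1/5$ & $1/5$\\
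$\mathcal F_p$ & $1$ & $(p-2)/(3p-2)$ & $\alpha_p$\\
convex polynomials of degree $\le p$ & $1$ & $(p-3)/(3p+1)$ & $\alpha_p$\\\bottomrule
\end{tabular}
\end{center}
Randomization thus gives a polynomial speedup for every degree, and all the randomized exponents tend to $1/3$ as $p\to\infty$. For fixed $p$, gaps remain in the last two rows, and the lower bounds do not include the factor $\log(1/\epsilon)$. Our constants are large, and we make no claim about practical performance.

\subsection{Related works}
Newton's method converges linearly from any point when all Hessians are within a constant factor of each other \cite{KSJ}. This is the case $p=2$ of our assumption. Relative smoothness \cite{LFN} and quartic regularity \cite{N22} give linear rates when a suitable reference function or norm is supplied. Here neither is available. Recent work on Lipschitz Hessians reduces the number of linear solves per iteration \cite{D26} or the number of Hessians \cite{ZCLZ}, within sublinear rates.

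The closest results concern objectives with explicit structure. For $\ell_p$ regression, about $n^{(p-2)/(3p-2)}$ linear systems suffice \cite{AKPS,JLS}. This is slightly better than our general bound for $p\ge6$. Bullins \cite{B18} obtained the exponent $1/5$ for quartics with a given $\ell_4$ term. These methods use the individual terms of the objective, and general convex polynomials have no such decomposition. Slot, Steurer and Wiedmer \cite{SSW} minimize general convex polynomials in polynomial time by the ellipsoid method. Their structure theorem also starts from a Gaussian average of the Hessian. We know of no earlier oracle bound for general convex polynomials that is both sublinear in $n$ and free of condition numbers.

Several ingredients are borrowed. The estimating sequence with a segment search is from \cite{NGGD}. Growing weights come from width reduction \cite{CKMST}, and our choice of norm is an analogue of Lewis weights \cite{JLS}. Newton trial steps, and the use of the trust-region multiplier to classify steps, follow \cite{JZJY}. Lemma~\ref{lem.rem} is a form of the engulfing property of \cite{GH}. The lower bounds use the chain of \cite{ASS,N21}, flat zones as in \cite{WS}, and hiding in Gaussian noise as in \cite{SER}. The deterministic bound is essentially known.

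\paragraph{Organization of the paper}
Section~\ref{sec.pre} fixes the setting. Section~\ref{sec.flat} constructs the trust region. Section~\ref{sec.alg} presents and analyzes the method, and Section~\ref{sec.lower} states the lower bounds. Two longer proofs are in the appendices.

\section{Preliminaries}\label{sec.pre}
We write $A[h]=h^TAh$ and $\|h\|_B=B[h]^{1/2}$, with dual norm $\|\cdot\|_B^*$. Eigenvalues, traces and projectors \emph{relative to $B$} are computed in coordinates where $B=I$. The symbol $\lesssim$ hides constants that depend only on $p$, $\kappa$ and fixed exponents such as $\theta$. ``Large $n$'' means larger than such a constant.

\begin{assumption}\label{as.poly}
The function $f$ is twice continuously differentiable. For known $\kappa\ge1$ and even $p\ge4$, there is an unknown polynomial $q$ of degree at most $p$ such that $H=\nabla^2f$ and $Q=\nabla^2q$ satisfy $0\preceq Q(x)\preceq H(x)\preceq\kappa Q(x)$ for all $x$.
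\end{assumption}
\begin{assumption}\label{as.start}
We are given $x_0,R,V$ such that the ball $\|x-x_0\|\le R$ contains $\{f\le f(x_0)\}$, and $f-f^*\le V$ on this ball.
\end{assumption}
\begin{definition}
An oracle call returns $f(x)$, $\nabla f(x)$ and $H(x)$. A point $x$ is an $\epsilon$-solution if $f(x)-f^*\le\epsilon V$.
\end{definition}

The Taylor remainder
\[
e_y(h)=f(y+h)-f(y)-\langle\nabla f(y),h\rangle=\int_0^1(1-t)H(y+th)[h]\,dt
\]
is nonnegative and convex in $h$.

\begin{lemma}\label{lem.rem}
For all $y,u,h\in\R^n$, $t\in\R$ and $\tau\ge1$:
\begin{enumerate}
\item[(a)] $H(y+th)[h]\lesssim(1+|t|^{p-2})e_y(h)$. Hence $e_y(th)\lesssim(t^2+|t|^p)e_y(h)$ and $e_{y+h}(-h)\lesssim e_y(h)$.
\item[(b)] Both $e_y(h+u)$ and $e_{y+u}(h)$ are $\lesssim e_y(h)+e_y(u)$.
\item[(c)] $H(y+u)[h]\lesssim\tau^{p-2}e_y(h)+\tau^{-2}e_y(u)$.
\item[(d)] If $f-f^*\le\delta$ at the points $y,z,z'$, then $e_y(z-z')\lesssim\delta$.
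\end{enumerate}
\end{lemma}
\begin{proof}
The function $\pi(t)=Q(y+th)[h]$ is a nonnegative polynomial of degree at most $p-2$. By equivalence of norms, its coefficients are $\lesssim\int_0^1(1-t)\pi(t)dt$ in absolute value. This gives (a).

Convexity gives $2e_y(h+u)\le e_y(2h)+e_y(2u)$. Also
\[
e_{y+u}(h)\le e_{y+u}(h)+e_{y+u}(-h)=e_y(u+h)+e_y(u-h)-2e_y(u).
\]
With (a), these prove (b). For (c), note that $\tau^2H(y+u)[h]\lesssim e_{y+u}(\tau h)\lesssim\tau^pe_y(h)+e_y(u)$. For (d), apply (a) and (b) at a minimizer $x^*$, where $e_{x^*}(z-x^*)=f(z)-f^*$.
\end{proof}

\begin{lemma}\label{lem.stein}
Let $\xi\sim N(0,I)$, let $\Pi$ be an orthogonal projector, and put $z=(I-\Pi)\xi$. Then
\[
\E\,e_z(\Pi\xi)\le\tr(\Pi\,\E H(\xi))\lesssim\E\,e_z(\Pi\xi).
\]
\end{lemma}
\begin{proof}
Convexity gives $e_z(h)\le\langle\nabla f(z+h)-\nabla f(z),h\rangle\le e_z(2h)\lesssim e_z(h)$. Take $h=\Pi\xi$, which is independent of $z$. By Gaussian integration by parts, the middle term has mean $\tr(\Pi\,\E H(\xi))$.
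\end{proof}
Assumption~\ref{as.poly} is invariant under affine changes of variables, so both lemmas may be used in any coordinates.

\section{Shaping the Trust Region with Random Hessians}\label{sec.flat}
\subsection{Concentration of the Hessian}
\begin{theorem}\label{thm.conc}
Let $Q$ be the Hessian of a convex polynomial of degree at most $p$ on $\R^n$, $n\ge3$, and let $\xi\sim N(0,I)$. For every odd $m$,
\[
\E\tr Q(\xi)^m\le C_{p,m}\,n\,(\log n)^{pm^2}\,\|\E Q(\xi)\|^m .
\]
\end{theorem}
The proof is in Appendix~\ref{app.conc}. Given a point $y$ and a matrix $B\succ0$, we sample at $y+\zeta$, where $\zeta=\rho\xi$, $\xi\sim N(0,B^{-1})$, and $\rho$ is independent and uniform on $[1,2]$. Define
\[
\bar H=\E H(y+\zeta),\qquad \Lambda(y,B)=\|B^{-1/2}\bar HB^{-1/2}\|,\qquad \cE(y,B)=\E[\rho^{-2}e_y(\zeta)].
\]
A small $\Lambda$ certifies a trust region, but $\Lambda$ need not be monotone in $B$. The \emph{energy} $\cE$ is monotone and serves as a potential.

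\begin{lemma}\label{lem.energy}
Work in coordinates where $B=I$. There is $c=c(p,\kappa)\in(0,1)$ such that:
\begin{enumerate}
\item[(a)] $e_y(h)\lesssim\Lambda\|h\|^2$ for $\|h\|\le1$.
\item[(b)] $\cE(y,I)\le\tr\bar H$, and $\cE(y,I)-\cE(y,I+3\Pi)\ge c\tr(\Pi\bar H)$ for every orthogonal projector $\Pi$. In particular, $\Lambda\le\cE/c$.
\item[(c)] For $B'\succeq I$, we have $0\le\cE(y,I)-\cE(y,B')\le\tr\big(\bar H(I-B'^{-1/2})\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By Lemma~\ref{lem.rem}(a) we may take $\|h\|=1$. Write $\xi=\gamma h+\xi_\perp$ with $\xi_\perp\perp h$. The polynomial $\pi(s,t)=\E Q(y+sh+t\xi_\perp)[h]$ is nonnegative, and $\E\pi(\rho\gamma,\rho)\le\Lambda$. The law of $(\rho\gamma,\rho)$ is fixed and has a density on $\R^2$. By equivalence of norms, $\pi(s,0)\lesssim\Lambda$ on $[0,1]$. Integrating gives the claim.

(b) The first inequality is Lemma~\ref{lem.stein} with $\Pi=I$. For the second, condition on $\rho$ and on $z=y+\rho(I-\Pi)\xi$. The function $\varphi(t)=\E\,e_z(t\rho\Pi\xi)$ is convex and vanishes at $0$. Terms linear in $\Pi\xi$ have mean zero, so the decrease in energy is
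\[
\E\big[\rho^{-2}(\varphi(1)-\varphi(1/2))\big]\ge\tfrac12\E[\rho^{-2}\varphi(1)].
\]
Now apply Lemma~\ref{lem.stein}.

(c) The first inequality is Jensen's. The map $S\mapsto\E[\rho^{-2}e_y(\rho S\xi)]$ is convex on matrices. Integration by parts shows that its gradient at $I$ is $\bar H$. Evaluate it at $S=B'^{-1/2}$.
\end{proof}

Fix $\theta\in(0,1/10]$ and put $\vartheta=\theta/12$ and $M=n^\vartheta$. A \emph{batch} consists of $\lceil M^7\rceil$ independent samples $\zeta_i$ and the average $\hat H$ of the matrices $H(y+\zeta_i)$. It is \emph{accurate} if, relative to $B$,
\[
\|\hat H-\bar H\|\le\Lambda/(2M^2)\qquad\text{and}\qquad e_y(\zeta_i)\le M\cE\ \text{ for all }i .
\]
\begin{lemma}\label{lem.batch}
For large $n$, a batch is accurate with probability at least $1-n^{-5}$.
\end{lemma}
\begin{proof}
Take $B=I$. For each $h$, the map $\rho\mapsto\E Q(y+\rho\xi)[h]$ is a nonnegative polynomial. Its values on $[1,2]$ are therefore $\lesssim$ its mean. Theorem~\ref{thm.conc} then gives $\E\|H(y+\zeta)\|^m\lesssim n(\log n)^{pm^2}\Lambda^m$.

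Choose a large fixed $m$. The event $\|H(y+\zeta)\|>M\Lambda$ then has probability at most $n^{-7}$, and it contributes at most $n^{-7}\Lambda$ to the mean. Replace such samples by zero. The matrix Hoeffding inequality \cite{Tropp} states that $N$ independent centered symmetric matrices of norm at most $b$ have an average of norm at least $t$ with probability at most $2ne^{-Nt^2/(8b^2)}$. For $b=M\Lambda$ and $t=\Lambda/(4M^2)$, this is at most $2ne^{-M/128}$.

Finally, $e_y(\zeta)$ is comparable to the remainder of $q$ at the step $\xi$, which is a polynomial in $\xi$. A Gaussian polynomial $P$ of degree at most $p$ satisfies $\E|P|^m\le C_{p,m}(\E|P|)^m$ \cite[Chapter 5]{Janson}. Markov's inequality gives $\Pr(e_y(\zeta)>M\cE)\le n^{-7}$. A union bound finishes the proof.
\end{proof}

\subsection{The flattening subroutine}
The subroutine shrinks the sampling distribution wherever the sampled curvature is large. Shrinking may expose higher curvature elsewhere, and the recursion removes that first. Put $\Gamma=8/c$, $J=n^{\vartheta^2}$ and $m=\lceil3/\vartheta^2\rceil$.

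\medskip\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Subroutine 1: $\operatorname{Flatten}(y,B,\mu,\bar\cE)$.} Run $\operatorname{Level}(\mu)$ and return the final $B$. All calls share the variable $B$.

\smallskip
$\operatorname{Level}(\nu)$: if $\nu\ge\Gamma\bar\cE$, return. Otherwise, for stages $i=1,\dots,m$, set $\tau=\Gamma^{i-m-1}\nu$ and repeat:
\begin{enumerate}
\item Run $\operatorname{Level}(M\nu)$, then draw a batch at $(y,B)$.
\item Relative to $B$, let $\Pi$ project onto the eigenvectors of $\hat H$ with eigenvalue at least $\tau$. Let $X$ be the sum of these eigenvalues.
\item If $X<\bar\cE J^{-i}$, end the stage. Otherwise \emph{shrink}: $B\leftarrow B+3B\Pi$.
\end{enumerate}}}

\begin{theorem}\label{thm.flat}
Suppose that $n$ is large and $\cE(y,B)\le\bar\cE\le n^2\mu$. With probability at least $1-n^{-3}$, Subroutine 1 makes at most $n^\theta$ oracle calls and returns $B_+\succeq B$ with $\Lambda(y,B_+)\le\mu$ and
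\begin{equation}\label{eq.cost}
(B_+-B)[h]\le n^\theta\mu^{-1}\bar\cE^{1-2/p}\delta^{2/p}\qquad\text{whenever } e_y(h)\le\delta\le\bar\cE .
\end{equation}
\end{theorem}
\begin{proof}
Assume for now that all batches are accurate. The energy never increases, so $\Lambda\le\Gamma\bar\cE$ throughout. We show, by downward induction on $\nu$, that $\operatorname{Level}(\nu)$ ends with $\Lambda\le\nu$ and draws at most $\Gamma J+1$ batches of its own per stage. This is clear if $\nu\ge\Gamma\bar\cE$.

Otherwise, each batch is drawn when $\Lambda\le M\nu$. Since $M\ge\Gamma^m$ for large $n$, its error is at most $\nu/(2M)\le\tau/2$. Consider a shrink $s$ with threshold $\tau_s$, rank $r_s$ and sum $X_s\ge r_s\tau_s$. Then $\tr(\Pi\bar H)\ge X_s/2$. By Lemma~\ref{lem.energy}(b), this shrink lowers the energy by at least $cX_s/2$.

We claim that the shrinks during stage $i$, including those of inner calls, satisfy
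\begin{equation}\label{eq.budget}
\textstyle\sum_sX_s\le\Gamma\bar\cE J^{-(i-1)}.
\end{equation}
For $i=1$ this holds because the energy is at most $\bar\cE$. For $i\ge2$, normalize $B=I$ at the end of stage $i-1$. The last batch had threshold $\tau/\Gamma$ and sum $X<\bar\cE J^{-(i-1)}$. Hence $\bar H\preceq\Pi\hat H+\frac{3\tau}{2\Gamma}I$. Every shrink during stage $i$ has $\tau_s\ge\tau$, because inner thresholds are at least $\Gamma^{-m}M\nu\ge\nu$. After any number of these shrinks, the current matrix $B'$ satisfies
\[
\tr(I-B'^{-1/2})\le\tfrac12\ln\det B'=\ln2\sum_sr_s\le\frac{\ln2}{\tau}\sum_sX_s .
\]
Lemma~\ref{lem.energy}(c) now gives $\frac c2\sum_sX_s\le X+\frac2\Gamma\sum_sX_s$. Since $\Gamma=8/c$, we obtain \eqref{eq.budget}.

Each shrink made by stage $i$ itself has $X_s\ge\bar\cE J^{-i}$, so there are at most $\Gamma J$ of them. At the end of stage $m$, we have $X<\bar\cE J^{-m}\le\mu/n\le\tau$. Thus $\Pi=0$ and $\Lambda\le3\tau/2\le\nu$, which closes the induction.

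The recursion has at most $4/\vartheta$ nontrivial levels. The number of batches is therefore $\lesssim J^{4/\vartheta}=M^4$, and the number of calls is $\lesssim M^{11}$. Each shrink adds at most $3\hat H/\tau_s$ to $B$, and $\tau_s\ge\Gamma^{-m}\mu$. Lemma~\ref{lem.rem}(c), with parameter $(\bar\cE/\delta)^{1/p}$, gives $\hat H[h]\lesssim M\bar\cE^{1-2/p}\delta^{2/p}$. Summing over the shrinks proves \eqref{eq.cost}. Lemma~\ref{lem.batch} and a union bound over these $O(M^4)$ batches give the probability.
\end{proof}

\section{The Accelerated Trust-Region Method}\label{sec.alg}
\subsection{Algorithm design}
Set $K=\lceil n^{\alpha_p+\theta}\rceil$. Let $W=K$ if $p=4$ and $W=K^2$ if $p\ge6$, and put $\omega=n/W\ge1$. The constants $C_0,C_1\ge2$ are sufficiently large and depend only on $p$ and $\kappa$. Each \emph{phase} of the method halves an upper bound $\delta$ on the optimality gap.

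\medskip\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Algorithm 1: Accelerated Trust-Region Method with Random Hessians.}

Set $x=x_0$, $B=I/R^2$, $\delta=n^{p/2}V$. While $\delta>\epsilon V$, run the following phase.
\begin{enumerate}
\item Take up to $K$ Newton steps from $x$. Stop before the first one that is undefined or does not decrease $f$. Call the result $z_0$.
\item Set $B_0=\operatorname{Flatten}(z_0,B,\delta/W,C_0\omega\delta)$, $s=0$, $A=0$ and $L=C_1\delta/K$.
\item For $k=0,\dots,2K-1$:
\begin{enumerate}
\item If $p=4$, set $B_{k+1}=B_k+(K/\delta)H(z_k)$. Otherwise set $B_{k+1}=\operatorname{Flatten}(z_k,B_k,\delta/K,C_0\omega\delta)$.
\item Set $v_k=z_0-B_{k+1}^{-1}s$. Find $y_k\in[z_k,v_k]$ such that $g_k=\nabla f(y_k)$ satisfies
\begin{equation}\label{eq.search}
\langle g_k,z_k-y_k\rangle\ge0,\qquad\langle g_k,v_k-y_k\rangle\ge-\delta/4 .
\end{equation}
\item If $f(z_k)-f(y_k)>\delta/K$, set $z_{k+1}=y_k$ and skip (d) and (e).
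\item Set $z_{k+1}=y_k+d_k$, where $d_k$ and the multiplier $\lambda_k$ solve
\[
\min\Big\{\langle g_k,d\rangle+\tfrac L2\|d\|_{B_{k+1}}^2:\ \|d\|_{B_{k+1}}\le1\Big\}.
\]
\item If $\lambda_k=0$, let $a_k>0$ solve $La_k^2=A+a_k$. Set $A\leftarrow A+a_k$ and $s\leftarrow s+a_kg_k$.
\end{enumerate}
\item Set $x\leftarrow z_{2K}$, $B\leftarrow B_0/2$ and $\delta\leftarrow\delta/2$.
\end{enumerate}}}
\medskip

To find $y_k=z_k+t(v_k-z_k)$, let $\phi(t)=f(z_k+t(v_k-z_k))$. Take $t=0$ if $\phi'(0)\ge-\delta/4$, and otherwise $t=1$ if $\phi'(1)\le0$. In the remaining case, bisect until $\phi'(t)\in[-\delta/4,0]$.

\subsection{Global convergence in function value}
\begin{theorem}\label{thm.global}
Suppose that Assumptions~\ref{as.poly} and~\ref{as.start} hold, $n$ is large, and $2^{-n}\le\epsilon\le1/2$. With probability at least $1-1/n$, Algorithm 1 returns an $\epsilon$-solution after
\[
O\big(n^{\alpha_p+3\theta}\log(1/\epsilon)\big)
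\]
oracle calls. For small $\theta$, this is $O(n^{1/3}\log(1/\epsilon))$.
\end{theorem}
Smaller $n$ or $\epsilon$ are covered by appending variables $w$ and adding $V\|w\|^2/R^2$ to $f$. This changes $R$ and $V$ by constant factors, and it replaces $n$ by a multiple of $\max\{n,\log(1/\epsilon)\}$.

Subroutine 1 is called at most $n^2$ times. So with probability at least $1-1/n$, every call that meets the hypothesis of Theorem~\ref{thm.flat} also meets its conclusion. We work on this event. The proof consists of the next three lemmas.

\subsubsection{Growth of the norm}
Let $\cL_\delta=\{z:f(z)\le\min(f(x_0),f^*+\delta)\}$ and $\beta=C_0n^\theta W\omega^{1-2/p}$. We maintain the following invariant at the start of each phase:
\begin{equation}\label{eq.inv}
x\in\cL_\delta,\qquad \cE(z,B)\le C_0\omega\delta\ \text{ and }\ \|z-z'\|_B^2\le C_0\beta\quad\text{for all }z,z'\in\cL_\delta .
\end{equation}
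It holds initially. Indeed, $e_{x_0}(h)\le2V$ for $\|h\|\le R$, so Lemma~\ref{lem.rem} gives $\cE(z,I/R^2)\lesssim n^{p/2}V$. Also $\|z-z'\|_B\le2$.

\begin{lemma}\label{lem.norm}
Suppose that \eqref{eq.inv} holds and $z_0,\dots,z_k\in\cL_\delta$. Then
\begin{align}
e_{z_k}(h)&\lesssim(\delta/K)\|h\|_{B_{k+1}}^2&&\text{for }\|h\|_{B_{k+1}}\le1,\label{eq.cert}\\
\|z-z'\|_{B_{k+1}}^2&\lesssim n^{-\theta}K^3&&\text{for }z,z'\in\cL_\delta.\label{eq.diam}
\end{align}
The implied constant in \eqref{eq.cert} does not depend on $C_0$ or $C_1$. Moreover, $B_0/2$ satisfies both bounds in \eqref{eq.inv} with $\delta/2$ in place of $\delta$.
\end{lemma}
\begin{proof}
Since $C_0\omega W=C_0n\le n^2$, Theorem~\ref{thm.flat} applies in step 2. By Lemma~\ref{lem.energy}(b), $\cE(z_0,B_0)\le n\delta/W=\omega\delta$. Lemma~\ref{lem.rem} transfers this bound to any $z\in\cL_\delta$:
\[
\cE(z,B_0)\le\cE(z,B_0/2)\lesssim\omega\delta+\delta.
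\]
This is at most $C_0\omega\delta/2$ for large $C_0$. Also $e_{z_0}(z-z')\le C_0\delta$ by Lemma~\ref{lem.rem}(d). So \eqref{eq.cost} gives $(B_0-B)[z-z']\le\beta$, and hence $\|z-z'\|_{B_0}^2\le2C_0\beta$. This proves the last claim.

Let $p\ge6$. The energy is monotone, so Theorem~\ref{thm.flat} applies in step 3(a). Lemma~\ref{lem.energy}(a) gives \eqref{eq.cert}. Each of the at most $2K$ calls adds $\lesssim n^\theta K\omega^{1-2/p}$ to $\|z-z'\|^2$. The total is
\[
\lesssim n^\theta K^2\omega^{1-2/p}=n^{\theta+1-2/p}K^{4/p}\le n^{-\theta}K^3,
\]
because $\alpha_p(3-4/p)=1-2/p$ and $3-4/p\ge2$.

Let $p=4$. The tensor $D^4q$ is constant, and $Q(y+h)+Q(y-h)=2Q(y)+D^4q[h,h]$ for all $y$ and $h$. Both terms on the left are positive semidefinite. Using the identity at $z_k$ and then at $z_0$ gives
\[
e_{z_k}(h)\lesssim H(z_k)[h]+D^4q[h,h,h,h]\lesssim H(z_k)[h]+e_{z_0}(h).
\]
Together with Lemma~\ref{lem.energy}(a) at $(z_0,B_0)$, this proves \eqref{eq.cert}. Each update adds $\lesssim K$ to $\|z-z'\|^2$, by Lemma~\ref{lem.rem}(a),(d). The total is $\lesssim n^{\theta+1/2}K^{1/2}+K^2\lesssim n^{-\theta}K^3$.
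\end{proof}

\subsubsection{Iteration complexity}
\begin{lemma}\label{lem.phase}
If \eqref{eq.inv} holds, then all $z_k$ lie in $\cL_\delta$, and $z_{2K}\in\cL_{\delta/2}$.
\end{lemma}
\begin{proof}
Clearly $z_0\in\cL_\delta$. Suppose that $z_0,\dots,z_k\in\cL_\delta$, and use the norm of $B_{k+1}$. By \eqref{eq.search},
\[
0\le e_{y_k}(z_k-y_k)\le f(z_k)-f(y_k).
\]
If step (d) is reached, the right side is at most $\delta/K$. Then Lemma~\ref{lem.rem} and \eqref{eq.cert} give $e_{y_k}(h)\lesssim\delta/K$ for $\|h\|=1$. For large $C_1$ it follows that $e_{y_k}(h)\le\frac L2\|h\|^2$ whenever $\|h\|\le1$.

If $\lambda_k>0$, then $\|g_k\|^*>L$, and $f(y_k)-f(z_{k+1})\ge\|g_k\|^*-L/2>\delta/K$. If $\lambda_k=0$, then
\begin{equation}\label{eq.short}
f(y_k)-f(z_{k+1})\ge(\|g_k\|^*)^2/(2L).
\end{equation}
So $f(z_k)$ is nonincreasing, and $z_{k+1}\in\cL_\delta$. Every iteration that leaves $A$ unchanged lowers $f$ by more than $\delta/K$. Hence $A$ is updated at least $K$ times. Each update raises $\sqrt A$ by between $1/(2\sqrt L)$ and $1/\sqrt L$. At the end of the phase, $K^2/(4L)\le A\le4K^2/L$.

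For the current matrix $B_j$, define
\[
\psi(z)=\tfrac12\|z-z_0\|_{B_j}^2+\sum_ia_i\big(f(y_i)+\langle g_i,z-y_i\rangle\big),
\]
where the sum runs over the updates made so far. We claim that
\begin{equation}\label{eq.est}
\min\psi\ge A\,(f(z_k)-\delta/4).
\end{equation}
Enlarging the matrix preserves \eqref{eq.est}, and so does decreasing $f(z_k)$. After step (a), the minimizer of $\psi$ is $v_k$. An update therefore changes $\min\psi$ by
\[
a_k\big(f(y_k)+\langle g_k,v_k-y_k\rangle\big)-\tfrac12a_k^2(\|g_k\|^*)^2 .
\]
Now $f(y_k)\le f(z_k)$, \eqref{eq.search}, \eqref{eq.short} and $La_k^2=A+a_k$ give \eqref{eq.est} for the next iterate.

By convexity, $\psi(x^*)\le Af^*+\frac12\|x^*-z_0\|_{B_j}^2$. Combining this with \eqref{eq.est} and \eqref{eq.diam},
\[
f(z_{2K})-f^*\le\frac\delta4+\frac{2C_1\delta}{K^3}\|x^*-z_0\|_{B_{2K}}^2\le\frac\delta4+O(n^{-\theta})\,\delta\le\frac\delta2 .\qedhere
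\]
\end{proof}

\subsubsection{Oracle complexity}
\begin{lemma}
Each phase makes $O(n^{\alpha_p+2\theta})$ oracle calls.
\end{lemma}
\begin{proof}
Only the segment search remains to be counted. By \eqref{eq.est},
\[
\tfrac12\|v_k-x^*\|_{B_{k+1}}^2=\psi(x^*)-\min\psi\le\tfrac12\|x^*-z_0\|_{B_{k+1}}^2+A\delta/4\lesssim K^3 .
\]
With \eqref{eq.diam}, this gives $\|v_k-z_k\|_{B_{k+1}}^2\lesssim K^3$. By \eqref{eq.cert} and Lemma~\ref{lem.rem}(a), $\phi''\lesssim\delta K^{3p/2}$ on $[0,1]$. So the bisection stops after $O(\log n)$ steps.
\end{proof}
Lemmas~\ref{lem.norm} and~\ref{lem.phase} propagate \eqref{eq.inv}. There are $\lceil\log_2(n^{p/2}/\epsilon)\rceil$ phases, and Theorem~\ref{thm.global} follows.

\subsection{Local convergence rate}
Suppose that $H(x^*)\succ0$ and that $H$ is Lipschitz near $x^*$. The latter is automatic for polynomials. Near $x^*$, the gap is comparable to $\|x-x^*\|^2$. The classical Newton estimate then gives $\delta_{\rm loc}\in(0,V/2]$ such that the Newton step $x\mapsto x_+$ satisfies
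\begin{equation}\label{eq.quad}
f(x_+)-f^*\le\frac{(f(x)-f^*)^2}{2\delta_{\rm loc}}\qquad\text{whenever }f(x)-f^*\le\delta_{\rm loc}.
\end{equation}
\begin{theorem}\label{thm.local}
In this case, and on the event of Theorem~\ref{thm.global}, Algorithm 1 reaches an $\epsilon$-solution within
\[
O\big(n^{\alpha_p+3\theta}\log(V/\delta_{\rm loc})+\log\log(4/\epsilon)\big)
\]
oracle calls. It does not need to know $\delta_{\rm loc}$.
\end{theorem}
\begin{proof}
After $O(\log(nV/\delta_{\rm loc}))$ phases, either the method has stopped or the gap is at most $\delta_{\rm loc}$. By \eqref{eq.quad}, step 1 of the next phase then accepts every Newton step. The gap after $j$ of them is at most $V2^{-2^j}$. It suffices to take $j=\lceil\log_2\log_2(1/\epsilon)\rceil$, which is at most $K$.
\end{proof}

\section{The Limit of Global Acceleration}\label{sec.lower}
\begin{theorem}\label{thm.lower}
Let $p\ge4$ be even, let $n$ be large, and let $\epsilon\le n^{-2p}$. Consider problems that satisfy Assumption~\ref{as.start} with $x_0=0$, $R=4$ and a suitable constant $V=V(p)$. Finding an $\epsilon$-solution requires:
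\begin{enumerate}
\item[(i)] $\Omega(n)$ calls for a deterministic method, on convex quartic polynomials;
\item[(ii)] $\Omega\big((n/\log n)^{(p-2)/(3p-2)}\big)$ calls for a randomized method, on $\mathcal F_p$ with $\kappa=2$, even if the oracle returns all derivatives;
\item[(iii)] $\Omega\big(n^{(p-3)/(3p+1)}\big)$ calls for a randomized method, on convex polynomials of degree at most $p$.
\end{enumerate}
A randomized method is only required to succeed with probability $1/2$ on each instance.
\end{theorem}
The proof is in Appendix~\ref{app.lower}. At $\epsilon=n^{-2p}$, the factor $\log(1/\epsilon)$ in Theorem~\ref{thm.global} is $O(\log n)$. So the exponents in the table of Section 1.2 can be compared directly.

\appendix
\section{Technical proofs in Section~\ref{sec.flat}}\label{app.conc}
\subsection*{Proof of Theorem~\ref{thm.conc}}
Here $e$ denotes the remainder of the convex polynomial $q$. Put $\bar Q=\E Q(\xi)$ and $\Lambda=\|\bar Q\|$. We bound the curvature $Q(\xi)[u(\xi)]$ along directions $u(\xi)$ that depend on the sample in increasingly general ways.

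\emph{Step 1: partial isometries.} Let $\Pi=U^TU$ and $\Pi'=UU^T$ be orthogonal projectors. We claim that
\begin{equation}\label{eq.iso}
\E\,Q(\xi)[U\xi]\lesssim\tr\big((\Pi+\Pi')\bar Q\big).
\end{equation}
Let $\eta$ be an independent copy of $\xi$, and put $z=(I-\Pi)\xi$. By Lemmas~\ref{lem.rem}(b) and~\ref{lem.stein},
\begin{equation}\label{eq.indep}
\E\,e_\xi(\Pi\eta)\lesssim\E\big[e_z(\Pi\eta)+e_z(\Pi\xi)\big]\le2\tr(\Pi\bar Q).
\end{equation}
This holds for every projector. Put $\tilde\xi=z+\Pi\eta$. We move the base point from $\xi$ to $z$ and then to $\tilde\xi$, using Lemma~\ref{lem.rem}:
\[
Q(\xi)[U\xi]\lesssim e_\xi(U\xi)\lesssim e_{\tilde\xi}(U\xi)+e_z(\Pi\xi)+e_z(\Pi\eta).
\]
The vector $\tilde\xi$ is standard Gaussian and independent of $U\xi=U\Pi\xi$. So $(\tilde\xi,U\xi)$ has the law of $(\xi,\Pi'\eta)$. Lemma~\ref{lem.stein} and \eqref{eq.indep} for $\Pi'$ now give \eqref{eq.iso}.

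\emph{Step 2: linear maps.} We pass to an arbitrary matrix $U$ at a logarithmic cost, in the spirit of \cite{BL}. Let $\sigma=\|U\|$. Write $U=\int_0^\sigma U_t\,dt$, where $U_t$ is the partial isometry formed by the singular pairs whose singular value exceeds $t$. The function $w(t)=\tr((U_t^TU_t+U_tU_t^T)\bar Q)$ satisfies
\[
w(t)\le2\tr\bar Q,\qquad\int_0^\sigma2t\,w(t)\,dt=\tr\big((U^TU+UU^T)\bar Q\big).
\]
By Minkowski's inequality and \eqref{eq.iso}, $(\E Q(\xi)[U\xi])^{1/2}\lesssim\int_0^\sigma\sqrt{w(t)}\,dt$. Split the integral at $\sigma/\sqrt n$, and use the Cauchy--Schwarz inequality on the upper part. This gives
\begin{equation}\label{eq.lin}
\E\,Q(\xi)[U\xi]\lesssim\log n\cdot\tr\Big(\big(UU^T+U^TU+\tfrac1n\|U\|_F^2I\big)\bar Q\Big).
\end{equation}

\emph{Step 3: multilinear maps.} Fix $j\ge1$, and write $\xi=(\xi_1+\dots+\xi_j)/\sqrt j$ with independent standard Gaussians $\xi_l$. We claim that for $0\le i\le j$, every $i$-linear map $T$ into $\R^n$ satisfies
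\begin{equation}\label{eq.multi}
\E\,Q(\xi)[T(\xi_1,\dots,\xi_i)]\le(C_p\log n)^i\Lambda\|T\|_F^2 .
\end{equation}
For $i=0$ this is the definition of $\Lambda$. For $i\ge1$, write $T(\xi_1,\dots,\xi_i)=U\xi_i$, where $U$ is multilinear in $\xi_1,\dots,\xi_{i-1}$. Condition on all variables except $\xi_i$, and apply \eqref{eq.lin} to $q$ as a convex polynomial in $\xi_i$. With $u_1,\dots,u_n$ the standard basis, the left side of \eqref{eq.multi} is
\[
\lesssim\log n\cdot\E\Big[\sum_aQ(\xi)[Uu_a]+\sum_aQ(\xi)[U^Tu_a]+\frac1n\sum_{a,b,l}Q(\xi)[U_{ab}u_l]\Big].
\]
Each direction here is $(i-1)$-linear. Their squared Frobenius norms, with the displayed weights, sum to $3\|T\|_F^2$. Induction proves \eqref{eq.multi}.

\emph{Step 4: polynomial maps.} Let $u:\R^n\to\R^n$ have degree at most $j$, with Hermite components $u^{(0)},\dots,u^{(j)}$. Define symmetric $i$-linear maps $T_i$ by
\[
\E\big[u^{(i)}(\xi)e^{\langle t,\xi\rangle-\|t\|^2/2}\big]=T_i(t,\dots,t).
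\]
Then $\E\|u^{(i)}\|^2=i!\,\|T_i\|_F^2$. Testing against the same exponentials shows that
\[
u^{(i)}(\xi)=j^{i/2}\,\E[T_i(\xi_1,\dots,\xi_i)\mid\xi].
\]
Since $Q(\xi)\succeq0$, the conditional Jensen inequality and \eqref{eq.multi} yield
\begin{equation}\label{eq.polyfield}
\E\,Q(\xi)[u(\xi)]\le C_{p,j}(\log n)^j\Lambda\,\E\|u(\xi)\|^2 .
\end{equation}

\emph{Step 5: moments.} The case $m=1$ is trivial, so let $m=2k+1\ge3$. Apply \eqref{eq.polyfield} to the maps $Q(\xi)^ku_a$, of degree at most $kp$, and sum over $a$. With H\"older's inequality,
\[
\E\tr Q^m\le C(\log n)^{kp}\Lambda\,\E\tr Q^{m-1}\le C(\log n)^{kp}\Lambda\,n^{1/m}(\E\tr Q^m)^{1-1/m}.
\]
Rearranging proves the theorem.\qed

\section{Technical proofs in Section~\ref{sec.lower}}\label{app.lower}
Let $T$ be a large integer with $T\le n/2$. Given $v_1,\dots,v_T\in\R^n$ and $v_{T+1}=0$, put
\[
t_j(x)=\langle v_j-v_{j+1},x\rangle,\quad N(x)=\sqrt{1+\|x\|^2},\quad s=T^{-3/2},\quad U=Ts^p,\quad b=5^{-p/2}U .
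\]
All three instances have the form $f=q+r$, where
\[
q(x)=\sum_{j=1}^Tt_j(x)^p-4s^{p-1}\langle v_1,x\rangle+bN(x)^p .
\]
This is a convex polynomial with $\nabla^2q\succeq pbN^{p-2}I$. We call the terms $t_j^p$ \emph{links}.

\begin{lemma}\label{lem.chain}
Suppose that the matrix $(v_1,\dots,v_T)$ has singular values in $[1/2,2]$, and that $|r|\le bN^p/2$. Then Assumption~\ref{as.start} holds with $x_0=0$, $R=4$ and $V=V(p)$. If $|\langle v_{i+1},x\rangle|\le s\|x\|$ for some $i\le T/4$, then $x$ is not an $n^{-2p}$-solution.
\end{lemma}
\begin{proof}
There is $\bar x$ with $\langle v_j,\bar x\rangle=(T+1-j)s$ for all $j$ and $\|\bar x\|\le2$. Hence $f^*\le U-4U+\frac32U=-\frac32U$.

Next, $\langle v_1,x\rangle=\sum_{j\le i}t_j+\langle v_{i+1},x\rangle$, and $t^p-4s^{p-1}t\ge-4s^p$ for all $t$. Therefore
\begin{equation}\label{eq.chain}
f(x)\ge-4is^p-4s^{p-1}|\langle v_{i+1},x\rangle|+bN^p/2 .
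\end{equation}
For $i=T$, this shows that $f^*\ge-4U$. It also shows that $f(x)\le f(0)$ implies $N^p\le10\cdot5^{p/2}$, and so $\|x\|\le4$. On this ball $f$ is bounded by a constant depending only on $p$.

For large $T$ we have $8s^p\le b$. Under the hypothesis on $x$, \eqref{eq.chain} then gives $f(x)\ge-U$. The gap is at least $U/2\ge n^{1-3p/2}/2$, which exceeds $n^{-2p}V$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm.lower}}
We treat the output as the last query. Suppose that there are $k\le T/4$ queries $x_1,\dots,x_k$. By Lemma~\ref{lem.chain}, it suffices to show that $|\langle v_{k+1},x_k\rangle|\le s\|x_k\|$. For randomized methods, we condition on the random seed and choose the instance at random.

\emph{(i)} Take $p=4$, $r=0$ and $T=\lfloor n/2\rfloor$. Fix a unit vector $v_1$. After query $i$, choose a unit vector $v_{i+1}$ orthogonal to $v_1,\dots,v_i$ and to $x_1,\dots,x_i$. At the end, choose the remaining vectors in the same way. Links $j>i$ have zero value, gradient and Hessian at $x_i$. So the answers are consistent, and $\langle v_{k+1},x_k\rangle=0$.

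\emph{(ii)} Let $v_1,\dots,v_T$ be a uniformly random orthonormal frame. Fix a smooth $\chi$ with $\chi(u)=u^p$ for $|u|\le1$ and $\chi(u)=0$ for $|u|\ge2$. Define $\gamma$ by $\gamma^{p-2}=c'b$, for a small constant $c'$, and set
\[
r=-\sum_j(\gamma N)^p\,\chi\big(t_j/(\gamma N)\big).
\]
Then $\gamma\le s$ and $T\gamma^2\le1$. The first and second derivatives of $(t,w)\mapsto w^p\chi(t/w)$ are $O(w^{p-1})$ and $O(w^{p-2})$. Also $\sum_jt_j(h)^2\le4\|h\|^2$. The chain rule gives
\[
|r|\lesssim T\gamma^pN^p,\qquad|\nabla^2r[h]|\lesssim(\gamma N)^{p-2}(4+T\gamma^2)\|h\|^2 .
\]
For small $c'$ we obtain $|r|\le bN^p/2$ and $\frac23\nabla^2q\preceq\nabla^2f\preceq\frac43\nabla^2q$. So $f\in\mathcal F_p$ with $\kappa=2$.

Wherever $|t_j|<\gamma N$, link $j$ cancels against the $j$th term of $r$. Consider the simulated run in which query $i$ is answered with all terms $j>i$ deleted. There $x_i$ depends only on $v_1,\dots,v_i$. Given these vectors, each later $v_j$ is uniform on the unit sphere of their orthogonal complement. Thus
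\[
|\langle v_j,x_i\rangle|\le\gamma\|x_i\|/2\qquad\text{for all }j>i\text{ and all }i\le k,
\]
except with probability at most $2T^2e^{-n\gamma^2/16}$. On this event, the simulated function agrees with $f$ near every query. The true run then equals the simulated run, and it fails. Finally, $\gamma^2$ is a constant times $T^{-(3p-2)/(p-2)}$. The exceptional probability is $o(1)$ if $T$ is a small multiple of $(n/\log n)^{(p-2)/(3p-2)}$.

\emph{(iii)} Let $v_1,\dots,v_T$ and $a$ be independent $N(0,I/n)$ vectors. Let $r$ be an independent centered Gaussian form of degree $p$, with
\[
\E\,r(x)r(x')=\sigma^2\,\E[\langle a,x\rangle^p\langle a,x'\rangle^p],\qquad\sigma^2=25\cdot2^pT^3n^2 .
\]
On the unit sphere, $r(x)$ has variance $\lesssim\sigma^2n^{-p}$. Let $\|r\|$ be the maximum of $|r|$ on that sphere. Banach's theorem says that a symmetric multilinear form on Euclidean space attains its norm on the diagonal. Hence
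\[
\|\nabla r(x)\|\le p\|r\|\,\|x\|^{p-1},\qquad\|\nabla^2r(x)\|\le p^2\|r\|\,\|x\|^{p-2}.
\]
So $\|r\|$ is at most twice the maximum of $|r|$ over a $1/(2p)$-net, which has at most $(4p+1)^n$ points. With probability $1-o(1)$, this gives $\|r\|\lesssim\sigma n^{(1-p)/2}$. This is at most $b/p$ if $T$ is a small multiple of $n^{(p-3)/(3p+1)}$. Then $f$ is a convex polynomial. Since $T=o(n)$, the hypotheses of Lemma~\ref{lem.chain} hold with probability $1-o(1)$.

Give the method $v_1$ at the start. At query $i$, give it $v_{i+1}$ and the Hessian of $S+r$ at $x_i$, where $S=\sum_jt_j^p$. By Euler's identity, this determines the oracle's answer. The Hessian consists of at most $n^2$ linear functionals of $S+r$. Orthonormalize them against all earlier ones, in the inner product $\E[\ell(r)\ell'(r)]$. Given the $v_j$ and the past, the new observations are independent $N(\ell(S),1)$ variables.

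Define an ideal experiment by replacing $S$ with $S_i=\sum_{j\le i}t_j^p$ in the new observations at query $i$. In it, $x_i$ and its functionals are independent of $v_{i+1},\dots,v_T$, which determine $S-S_i$. Each vector $v_j-v_{j+1}$ is Gaussian with covariance $2I/n$ or $I/n$. By the choice of the covariance of $r$, each normalized functional satisfies
\[
\E\,\ell(S-S_i)^2\le T^2\,2^p/\sigma^2.
\]
By the chain rule, the relative entropy of the ideal experiment with respect to the true one is at most $\frac12\,Tn^2\cdot T^22^p/\sigma^2=1/50$. Pinsker's inequality bounds their total variation distance by $1/10$.

In the ideal experiment, Chebyshev's inequality gives
\[
\Pr\big(|\langle v_{k+1},x_k\rangle|>s\|x_k\|\big)\le T^3/n=o(1).
\]
So with probability at least $9/10-o(1)$, the true instance is a convex polynomial on which the method fails.\qed

\end{document}
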